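\documentclass[leqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
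\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oQ}{\overline{\mathbb{Q}}}
\newcommand{\oX}{\overline{X}}
\newcommand{\wh}{\widehat}

\title[Potential density and dense orbits]
{Potential density and Zariski dense orbits for cohomologically hyperbolic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P55, 14G05, 14M22, 14B20}
\keywords{Potential density, Zariski dense orbit, Cohomologically hyperbolic map, Rationally connected variety, Arithmetic degree}

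\begin{document}

\begin{abstract}
Let $f$ be a cohomologically hyperbolic dominant rational self-map of a projective variety $X$ of arbitrary dimension.
When $X$ is rationally connected and defined over a number field, we show that some rational curve has a Zariski dense orbit, so that $X$ satisfies potential density.
For arbitrary $X$, we prove the Zariski dense orbit conjecture for $f$ over every algebraically closed field of characteristic zero other than $\oQ$, and over $\oQ$ we find a curve with a Zariski dense orbit.
For endomorphisms of normal rationally connected varieties, we also obtain densely many rational points of maximal arithmetic degree over one number field.
The main tool is an equisingularity statement which holds simultaneously for all invariant subschemes containing a given periodic subvariety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

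Let $X$ be a projective variety over a number field $K$.
One says that $X$ satisfies \textit{potential density} if $X(L)$ is Zariski dense for some finite extension $L$ of $K$.
This is expected whenever $X$ is rationally connected, but there are few ways of producing rational points.
One of them is to iterate a self-map, and Jia, Shibata and Zhang proposed the following.

\begin{conjecture}[{\cite[Conjecture 1.2]{JSZ}}]\label{c:pd}
A projective variety over a number field which has an int-amplified endomorphism satisfies potential density.
\end{conjecture}

Behind it lies a conjecture of Medvedev--Scanlon \cite{MS} and Amerik--Bogomolov--Rovinsky \cite{ABR}.

\begin{conjecture}[Zariski dense orbit conjecture]\label{c:zdo}
Let $f$ be a dominant rational self-map of a variety $X$ over an algebraically closed field $\bk$ of characteristic zero.
If every $f$-invariant rational function is constant, then some point of $X(\bk)$ has a well-defined and Zariski dense orbit.
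\end{conjecture}

We study both problems for the following class of maps.

\begin{definition}
A dominant rational self-map $f$ of a projective variety of dimension $d\geq1$ is \textit{cohomologically hyperbolic} if one of its dynamical degrees $\lambda_0(f),\dots,\lambda_d(f)$ is strictly larger than all the others.
\end{definition}

Such a map has no nonconstant invariant function, so Conjecture~\ref{c:zdo} predicts a dense orbit.
A surjective endomorphism is cohomologically hyperbolic if and only if $f^*D-D$ is big for some Cartier divisor $D$ (cf.~\cite[\S3]{Xie25}).
Thus polarised, int-amplified and amplified endomorphisms are examples.
The class also contains many automorphisms and birational maps, such as H\'enon maps and their products.

\begin{remark}
Here is the earlier work closest to ours.
\begin{enumerate}[leftmargin=2em]
\item Conjecture~\ref{c:pd} is proved in \cite{JSZ} for non-uniruled varieties, and in dimension $\leq3$ for varieties which are rationally connected or $\bQ$-factorial klt.
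For rationally connected varieties of dimension $d$, it is deduced there from Conjecture~\ref{c:zdo} in dimension $<d$.
\item Conjecture~\ref{c:zdo} holds when $\bk$ is uncountable (cf.~\cite{AC}, \cite{BGR}).
In general, a dense orbit appears after an extension of $\bk$ whose transcendence degree is bounded in terms of $\dim X$.
Xie asked for the smallest transcendence degree needed \cite[Question 4.4]{Xie21}.
\item Over countable fields, the known cases include endomorphisms of projective surfaces (cf.~\cite{Xie19}, \cite{JXZ}) and of abelian varieties (cf.~\cite{GS}).
Over $\oQ$, Matsuzawa and Wang \cite{MW} treated cohomologically hyperbolic birational maps of threefolds, and Matsuzawa and Xie \cite{MX} treated birational maps with $\lambda_3<\lambda_1$.
\end{enumerate}
\end{remark}

Our first theorem has no restriction on the dimension, on the singularities, or on the indeterminacy of the map.

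\begin{theorem}\label{t:rc}
Let $X$ be a rationally connected projective variety over a number field $K$, and let $f\colon X\dashrightarrow X$ be cohomologically hyperbolic.
Then some rational curve in $X_{\oK}$ has a Zariski dense $f$-orbit.
In particular, $X$ satisfies potential density.
\end{theorem}

The rationally connected case of Conjecture~\ref{c:pd} is the special case where $f$ is int-amplified.
For arbitrary varieties we prove:

\begin{theorem}\label{t:zdo}
Let $X$ be a projective variety over an algebraically closed field $\bk$ of characteristic zero, and let $f\colon X\dashrightarrow X$ be cohomologically hyperbolic.
\begin{enumerate}
\item If $\bk$ is not algebraic over $\bQ$, then some point of $X(\bk)$ has a well-defined and Zariski dense $f$-orbit.
\item If $\bk=\oQ$, then some irreducible curve in $X$ has a Zariski dense $f$-orbit.
\end{enumerate}
\end{theorem}

In (1), the pair $(X,f)$ need not descend to a smaller algebraically closed field.
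So, for cohomologically hyperbolic maps, $\oQ$ is the only field over which Conjecture~\ref{c:zdo} could fail, and the answer to Xie's question in characteristic zero is at most one.
We do not obtain a point with a dense orbit over $\oQ$, and we do not treat maps which are not cohomologically hyperbolic.

Following \cite{JSZ}, a surjective endomorphism $f$ of $X$ over $K$ satisfies $(DR)$ if, for some finite extension $L$ of $K$, there is a Zariski dense subset of $X(L)$ whose points have arithmetic degree $\lambda_1(f)$ and pairwise disjoint orbits.
The next result extends \cite[Theorem 1.11]{JSZ}, which concerns int-amplified endomorphisms of smooth threefolds.

\begin{theorem}\label{t:dr}
Let $X$ be a normal rationally connected projective variety over $K$, and let $f$ be a cohomologically hyperbolic surjective endomorphism of $X$.
Then $(X,f)$ satisfies $(DR)$.
\end{theorem}

The idea of enlarging an invariant subvariety step by step, with a curve which leaves it, comes from \cite[Lemma 3.1]{JSZ}.
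There, Conjecture~\ref{c:zdo} is used at each step to replace the curve by a point.
We keep all the curves instead.
We construct a chain $H_1\cup\dots\cup H_r$ in a reduction of $X$ modulo $p$, and smooth it to characteristic zero.

The difficulty is that the orbit closure $\cW$ of the smoothing has uncontrolled degree and singularities.
A priori, its reduction could just be the union of the orbit closures of the $H_i$.
To exclude this, we show that a periodic subvariety $Y$ of the reduction has one dense open subset along which \textit{all} invariant subschemes containing $Y$ are equisingular, once their branches not containing $Y$ are discarded (Section~\ref{s:uniform}).
A curve attached at a point of this open subset forces $\cW$ to contain a larger periodic subvariety, which does not depend on the smoothing (Section~\ref{s:chain}).

The equisingularity in question is a form of Hironaka's normal flatness.
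Its proof adapts the torsor argument of difference Galois theory (cf.~\cite{vdPS}) and the finiteness of totally invariant hypersurfaces due to Cantat \cite{Can} and Bell--Rogalski--Sierra \cite{BRS}.
The use of periodic points modulo $p$ follows Fakhruddin \cite{Fak} and Xie \cite{Xie24}.

\section{Preliminaries}\label{s:prelim}

\begin{setup}\textbf{Notation and Terminology}
\begin{enumerate}[leftmargin=2em]
\item Throughout, $K$ is a number field, $\bk$ is an algebraically closed field of characteristic zero, and $\bF$ is an algebraic closure of $\bF_p$.
Varieties are geometrically integral.
Points of schemes need not be closed.
\item For $L$ ample on $X$ and $d=\dim X$, the dynamical degrees are
\[
\lambda_i(f)=\lim_{n\to\infty}\big(((f^n)^*L)^i\cdot L^{d-i}\big)^{1/n},
\]
where the intersection number is computed on the graph of $f^n$.
Put $\mu_i=\lambda_i/\lambda_{i-1}$ and $\mu_{d+1}=0$.
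If $f$ is cohomologically hyperbolic, then $\mu_i>1>\mu_{i+1}$ for some $1\leq i\leq d$, and $\lambda_1(f)>1$ by log-concavity.
\item The \textit{orbit} of an irreducible curve is the orbit of its generic point.
When we call it Zariski dense, we also mean that it is well-defined.
\item A morphism $g$ from $\bP^1$ to a smooth variety $X$ is \textit{very free} if $g^*T_X$ is ample.
A smooth projective rationally connected variety over $\bk$ has a very free curve (cf.~\cite[IV.3]{Kol}).
\item The \textit{arithmetic degree} of $x\in X(\oK)$ under a surjective endomorphism $f$ is $\lim_n h_L(f^n(x))^{1/n}$, where $h_L\geq1$ is an ample height function.
\end{enumerate}
\end{setup}

We use two results from the literature.

\begin{theorem}[{Xie \cite[\S3]{Xie24}; see also \cite[proof of Theorem 3.1]{MX}}]\label{t:xie}
Let $f$ be a dominant rational self-map of a projective variety $X$, let $L$ be ample, and suppose that $\mu_i>\mu_{i+1}$.
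Given $0<\varepsilon<1$, the $\bR$-divisor
\[
(f^{2m})^*L+(\mu_i\mu_{i+1})^mL-(\varepsilon\mu_i)^m(f^m)^*L
\]
is big for all large $m$, on any birational model resolving $f^m$ and $f^{2m}$.
\end{theorem}

\begin{theorem}[{Hrushovski \cite{Hru}; see \cite[Theorem 0.1]{Var}}]\label{t:hru}
Let $g$ be a dominant rational self-map of a variety over $\bF$, and let $V$ be a dense open subset on which $g$ is defined.
Then $g$ has a periodic closed point whose orbit lies in $V$.
\end{theorem}

More precisely, if everything is defined over $\bF_q$, the cited theorem gives $y\in V(\bF)$ with $g(y)=\operatorname{Fr}_q^n(y)$ for some $n$.
Then $g^j(y)=\operatorname{Fr}_q^{nj}(y)\in V$ for all $j$.

\begin{lemma}\label{l:descent}
Let $\sigma$ be an endomorphism of a field $F$.
\begin{enumerate}
\item A subspace $U\subseteq F^N$ with $\sigma(U)\subseteq U$ is defined over the fixed field $F^\sigma$.
\item If $\phi_1,\dots,\phi_N\in F$ are linearly independent over $F^\sigma$, then $\det(\sigma^{j-1}\phi_i)_{1\leq i,j\leq N}\neq0$.
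\end{enumerate}
\end{lemma}

\begin{proof}
The reduced echelon basis of $U$ is unique, so $\sigma$ fixes it.
This gives (1).
If the determinant in (2) vanishes, then the vectors $\sigma^j(\phi_1,\dots,\phi_N)$, $j\geq0$, span a proper $\sigma$-stable subspace.
By (1), it lies in a hyperplane defined over $F^\sigma$.
\end{proof}

\begin{definition}\label{d:model}
Let $\Lambda\subseteq\bk$ be a strict henselisation, at a closed point, of a smooth $\bZ$-algebra.
It is a regular local ring with residue field $\bF$, and its maximal ideal $\fs$ satisfies $p\notin\fs^2$.
Let $\cX$ be a smooth projective $\Lambda$-scheme with geometrically integral fibres of dimension $d\geq1$, and let $\oX$ be its closed fibre.
Let $f\colon\cU\to\cX$ be an \'etale $\Lambda$-morphism, where $\cU\subseteq\cX$ is open and meets $\oX$.

A point $\eta\in\oX$ is \textit{periodic} if its orbit stays in $\cU$ and $f^n(\eta)=\eta$ for some $n\geq1$.
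We call $(\cX,f)$ a \textit{good model} if, for all such $\eta$ and $n$,
\begin{equation}\label{eq:good}
\text{the fixed field of $(f^n)^*$ on the residue field of $\eta$ is $\bF$.}
\end{equation}
\end{definition}

The next proposition is the only place where cohomological hyperbolicity is used in the proofs of Theorems~\ref{t:rc} and~\ref{t:zdo}.
It rests on the fact, shown in \cite{Xie24}, that most periodic points of a reduction are isolated.
We include the argument.

\begin{proposition}\label{p:model}
Let $f\colon X\dashrightarrow X$ be cohomologically hyperbolic over $\bk$.
Then there are a good model $(\cX,f)$ and an equivariant birational morphism $\cX_\bk\to X$ which is an open immersion on $\cU_\bk$.
If $\bk$ is not algebraic over $\bQ$, we can arrange that $\dim\Lambda\geq2$.
If $X$ is rationally connected, we can arrange that $\oX$ has a very free curve.
\end{proposition}

\begin{proof}
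Write $L_j=(f^j)^*L$ with $L$ ample.
Take $i$ with $\mu_i>1>\mu_{i+1}$, and $\varepsilon<1$ larger than $\mu_i^{-1}$ and $\mu_{i+1}$.
For large $m$, the number $b=(\varepsilon\mu_i)^m$ exceeds $1+(\mu_i\mu_{i+1})^m$.
By Theorem~\ref{t:xie}, the divisor $\Theta=L_{2m}-bL_m+(b-1)L_0$ is big, and it stays big when we replace $b$ by a nearby rational number.
Write
\[
T^{2m}-bT^m+b-1=(T-1)\sum\nolimits_j c_jT^j .
\]
Let $X'\to X$ be a smooth projective model resolving $f,\dots,f^{2m}$, and put $D=\sum c_jL_j$ on $X'$.
On the graph of the induced self-map of $X'$, with projections $p_1,p_2$, we have $p_2^*D-p_1^*D=p_1^*\Theta$.
After multiplying $D$ by a positive integer, it is integral and $p_2^*D-p_1^*(D+L')$ has a nonzero section $s$, where $L'$ is ample on $X'$.

Spread out $X'$, the graph, $D$, $L'$ and $s$ over a smooth $\bZ$-subalgebra of $\bk$.
We include a transcendental element in this algebra if $\bk$ has one, and we spread out a very free curve if $X$ is rationally connected.
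After shrinking the base and passing to a strict henselisation, we obtain $\cX$ and line bundles $\cD$ and $\cL$, with $\cL$ ample.
We also obtain $\cU$ on which $f$ is \'etale and $s$ does not vanish, and such that $\cU_\bk\to X$ is an open immersion.

Suppose that \eqref{eq:good} fails.
Let $Y$ be the closure of $\eta$, and let $\phi\in\bF(Y)\setminus\bF$ be $f^n$-invariant.
Extracting $p$-th roots, we may assume that $d\phi\neq0$.
By Theorem~\ref{t:hru}, there is a periodic closed point $y\in Y$ at which $Y$ and $\phi$ are smooth.
Say $f^N(y)=y$ with $n\mid N$.
Take local coordinates $\phi-\phi(y),z_2,\dots,z_{\dim Y}$ on $Y$ at $y$.
Near $y$, the fixed locus of $f^N|_Y$ is cut out by the $\dim Y-1$ functions $z_j\circ f^N-z_j$.
So it contains an irreducible curve through $y$.

Let $C$ be the smooth projective model of this curve, and let $u_j\colon C\to\oX$ be induced by $f^j$.
Each $u_j$ is nonconstant and sends the generic point into $\cU$.
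Pulling back $s$ gives
\[
\deg u_{j+1}^*\cD-\deg u_j^*\cD\geq\deg u_j^*\cL>0 .
\]
This contradicts $u_N=u_0$.
\end{proof}

\begin{lemma}\label{l:dense}
Let $(\cX,f)$ be a good model.
Let $z$ be a point of the generic fibre of $\cX$ whose orbit stays in $\cU$, and let $\cW\subseteq\cX$ be the closure of this orbit.
If $\cW\supseteq\oX$, then $\cW=\cX$.
\end{lemma}

\begin{proof}
Let $R$ be the local ring of $\cX$ at the generic point of $\oX$, and let $\fa\subsetneq R$ be the radical ideal of $\cW$.
Then $f^*\fa\subseteq\fa$.
Also $\fa\cap\Lambda=0$, because every component of $\cW$ dominates $\Spec\Lambda$.

Suppose that $\cW\neq\cX$.
Take a sufficiently ample line bundle, so that a nonzero section vanishes on $\cW$, and a $\Lambda$-basis of its sections restricts to a basis on $\oX$.
Trivialising the bundle, we get $\phi_1,\dots,\phi_N\in R$ with $\bF$-linearly independent residues, and $c_i\in\Lambda$, not all zero, with $\sum c_i\phi_i\in\fa$.
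Then $\sum c_i(f^j)^*\phi_i\in\fa$ for $0\leq j<N$.
The matrix $((f^j)^*\phi_i)$ is invertible over $R$, by \eqref{eq:good} and Lemma~\ref{l:descent}(2).
Hence every $c_i$ lies in $\fa$, a contradiction.
\end{proof}

\section{Invariant ideals along a periodic subvariety}\label{s:uniform}

In this section and the next, $(\cX,f)$ is a good model.

\begin{setup}\label{su:modules}\textbf{Periodic submodules.}
Let $\eta\in\oX$ be periodic with $f^n(\eta)=\eta$, and let $Y$ be its closure.
Let $R=\cO_{\cX,\eta}$, with maximal ideal $\fm$ and residue field $F$.
The endomorphism $\sigma=(f^n)^*$ of $R$ is faithfully flat, and $\sigma(\fm)R=\fm$.

Put $\Omega=\Omega_{\cX/\Lambda}$.
A \textit{tensor bundle} $E$ is a finite direct sum of bundles $\Omega^{\otimes a}\otimes(\Omega^\vee)^{\otimes b}$ with $a,b\geq0$.
As $f$ is \'etale, $\sigma$ acts semilinearly on the free $R$-module $E_\eta$, and its image generates $E_\eta$.

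A submodule $M\subseteq E_\eta$ is \textit{periodic} if $\sigma^j(M)\subseteq M$ for some $j\geq1$.
It is \textit{open} if it contains some $\fm^mE_\eta$.
A \textit{subquotient} is a module $M/M'$ with $M'\subseteq M\subseteq E_\eta$ periodic.
It is \textit{elementary} if $M'\supseteq\fm E_\eta$.
An $R$-linear map of subquotients is \textit{equivariant} if it commutes with a power of $\sigma$.
\end{setup}

\begin{lemma}\label{l:periodic}
If $\sigma^j(M)\subseteq M$, then $\sigma^j(M)$ generates $M$.
Annihilators of subquotients and minimal primes of periodic ideals are periodic.
\end{lemma}

\begin{proof}
Let $M'=R\,\sigma^j(M)$.
The module $E_\eta/(M'+\fm^mE_\eta)$ is the base change of $E_\eta/(M+\fm^mE_\eta)$ along $\sigma^j$, so the two have equal length.
Thus $M\subseteq M'+\fm^mE_\eta$ for all $m$, and $M=M'$.
The assertion on annihilators follows.

If $\fa=R\,\sigma^j(\fa)$, then $\sigma^j$ induces a flat surjective self-map of $\Spec R/\fa$.
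Such a map permutes the generic points.
\end{proof}

\begin{setup}\label{su:charts}\textbf{Charts and lattices.}
A \textit{chart} for $\eta$ is an \'etale morphism $\cX'\to\cX$ of finite type, together with a point $\eta'$ over $\eta$.
Let $Y'$ be the reduced closure of $\eta'$.
For $x\in Y'$, write $\cO_x=\cO_{\cX',x}$, let $\fp_x\subseteq\cO_x$ be the ideal of $Y'$, and let $E_x$ be the stalk of the pull-back of $E$.
For $M\subseteq E_\eta$ periodic, put
\[
M_x\coloneqq E_x\cap M\cO_{\eta'} .
\]
This commutes with localisation at generisations of $x$ in $Y'$.
We call $M_x/M'_x$ the \textit{lattice} of $M/M'$ at $x$.

If $M$ is open, then $E_x/M_x$ has no associated prime other than $\fp_x$.
Let $\cO_x\to S$ be a flat local homomorphism to a Noetherian local domain, such that $\fp=\fp_xS$ is prime.
The behaviour of associated primes under flat base change gives
\begin{equation}\label{eq:bc}
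M_xS=(E_x\otimes S)\cap MS_\fp\qquad\text{for $M$ open.}
\end{equation}

Arrange the modules $(\fs^a\fm^b+\fm^{a+b+1})E_\eta$ by increasing $a+b$, and then by increasing $a$.
We get a filtration $E_\eta=G^0\supseteq G^1\supseteq\cdots$ by open periodic submodules, which refines the $\fm$-adic one.
Its graded pieces are
\[
(\fs^a/\fs^{a+1})\otimes_\bF\Sym^b(N_Y)\otimes_F(E_\eta/\fm E_\eta),
\]
where $N_Y\subseteq\Omega_\eta/\fm\Omega_\eta$ is the conormal space of $Y$ in $\oX$.
So each $G^i/G^{i+1}$ is equivariantly isomorphic to an elementary subquotient.
At a smooth point $x$ of $Y'$, these isomorphisms identify the lattices.
Indeed, $\fp_x$ is then generated by a regular system of parameters of $\Lambda$ together with functions whose differentials are independent at $x$.
\end{setup}

\begin{definition}\label{d:uniform}
A point $x\in Y'$ is \textit{uniform} if the following hold for every tensor bundle $E$.
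\begin{enumerate}[label=(U\arabic*)]
\item $Y'$ is smooth at $x$.
\item $E_x/M_x$ is free over $\cO_{Y',x}$ for every periodic $M\supseteq\fm E_\eta$.
\item $(M+M')_x=M_x+M'_x$ for all open periodic $M,M'\subseteq E_\eta$.
\end{enumerate}
\end{definition}

The point $\eta'$ is uniform, and so is any generisation in $Y'$ of a uniform point.
By (U2), all elementary subquotients have free lattices at a uniform point.
Although Definition~\ref{d:uniform} imposes infinitely many conditions, we have:

\begin{proposition}\label{p:open}
The uniform points form an open subset of $Y'$.
\end{proposition}

We first treat (U2), then (U3) in codimension one, and then (U3) in general.

\begin{lemma}\label{l:first}
Conditions {\rm(U1)} and {\rm(U2)} hold in a neighbourhood of any uniform point $x$.
\end{lemma}

\begin{proof}
We may assume that $Y'$ is smooth and that $\Omega$ is trivial on $Y'$.
Each tensor bundle is associated with a representation of $\GL_d$ over $\bF$.
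Call $M/\fm E_\eta$, for $M\supseteq\fm E_\eta$ periodic, a \textit{periodic subspace}.
Choose a basis of $\Omega_\eta\otimes F$.
A finite tuple $v$ of periodic subspaces is then an $F$-point of a product $P$ of Grassmannians over $\bF$.

Periodicity gives $\sigma^j(v)\in\GL_d(F)\,v$ for some $j$.
So the orbit of $v$ in $P_F$ is unchanged by base change along the finite separable extension $\sigma^j\colon F\to F$.
The same holds for its closure and its boundary, with their reduced structures.
Apply \eqref{eq:good} and Lemma~\ref{l:descent}(1) to the graded pieces of their ideals.
We find that the orbit is the base change of a $\GL_d$-orbit $O_v\subseteq P$ defined over $\bF$.
Passing to the basis of $\Omega$ on $Y'$, we regard $v$ as a rational map $Y'\dashrightarrow O_v$.

Choose $v$ whose scheme-theoretic stabiliser in $\GL_{d,F}$ is minimal.
If $w$ is any further periodic subspace, then $(v,w)$ has the same stabiliser as $v$.
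So the projection $O_{(v,w)}\to O_v$ is an isomorphism.
Hence every periodic subspace extends to a subbundle on the open set where $v$ is a morphism to $O_v$.
That is, (U2) holds on this open set.

It remains to see that this open set contains $x$.
By (U2) at $x$, the map $v$ is a morphism to $\overline{O_v}$ near $x$.
Let $Z=\overline{O_v}\setminus O_v$.
Use the Pl\"ucker and Segre embeddings, followed by $\ell\mapsto\ell^{\otimes a}$, to embed $P$ equivariantly in the space of lines of a tensor representation.
For large $a$, the set $Z$ is the intersection of $P$ with the linear span $W$ of $Z$.
As $W$ is $\GL_d$-stable, it defines a periodic subspace.
The map $v$ defines a periodic line $\ell\not\subseteq W$.
By (U2) and (U3), the sum of the lattices of $\ell$ and $W$ at $x$ is a subbundle of rank $\dim W+1$.
Thus $\ell(x)\not\subseteq W$, which means that $v(x)\notin Z$.
\end{proof}

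\begin{lemma}\label{l:divisors}
Condition {\rm(U3)} fails at only finitely many points of codimension one in $Y'$.
\end{lemma}

\begin{proof}
Let $Y^\circ$ be the smooth locus of $Y$.
All but finitely many codimension one points of $Y'$ lie over $Y^\circ$.
By \eqref{eq:bc}, it suffices to treat the points of $Y^\circ$ in the trivial chart $\cX'=\cX$.

Let $Y_1\subseteq Y^\circ$ be a dense open subset on which $f^n$ is defined as a composite of \'etale maps, and which it sends into $Y^\circ$.
The scheme $(f^n)^{-1}(Y^\circ)$ is smooth of dimension $\dim Y$, so it coincides with $Y$ near $Y_1$.
In particular, $g=f^n\colon Y_1\to Y^\circ$ is \'etale.
For $\delta\in Y_1$ and $M$ open and periodic, \eqref{eq:bc} shows that the pull-back of $M_{g(\delta)}$ generates $(R\,\sigma(M))_\delta$.

Fix open periodic $M,M'\subseteq E_\eta$.
By Lemma~\ref{l:periodic}, the sequence of pairs $(R\,\sigma^i(M),R\,\sigma^i(M'))$, $i\geq0$, is periodic.
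Let $\Delta$ be the set of codimension one points of $Y^\circ$ where the equality in (U3) fails for one of these pairs.
It is finite, since it lies in the support of a coherent sheaf which vanishes at $\eta$.
For $\delta\in Y_1$, faithful flatness shows that $\delta\in\Delta$ if and only if $g(\delta)\in\Delta$.
Viewing $\Delta$ as a reduced divisor on $Y^\circ$, we get
\begin{equation}\label{eq:div}
g^*\Delta=\Delta|_{Y_1}.
\end{equation}

If the lemma is false, the divisors on $Y^\circ$ satisfying \eqref{eq:div} form a group of infinite rank.
The class group of $Y^\circ$ has finite rank.
(By de Jong's alterations it is enough to check this for a smooth projective variety over $\bF$, where $\operatorname{Pic}^0$ is torsion.)
So the classes $\phi\in F^\times/\bF^\times$ whose divisors satisfy \eqref{eq:div} form a group of infinite rank.
The homomorphism $\phi\mapsto\sigma(\phi)/\phi$ sends it to the finitely generated group $\cO(Y_1)^\times/\bF^\times$.
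Hence $\sigma(\phi)=c\phi$ for some nonconstant $\phi$ and some $c\in\bF^\times$.
As $c$ is a root of unity, a power of $\phi$ contradicts \eqref{eq:good}.
\end{proof}

\begin{lemma}\label{l:hartogs}
Suppose that {\rm(U1)} and {\rm(U2)} hold at $x$, and that {\rm(U3)} holds at each codimension one point of $Y'$ specialising to $x$.
Then $x$ is uniform.
\end{lemma}

\begin{proof}
Let $M$ be open and periodic.
The module $E_x/M_x$ has a finite filtration whose graded pieces
\[
Q^i=(M+G^i)_x/(M+G^{i+1})_x
\]
are torsion-free over $\cO_{Y',x}$.
The image of $G^i_x$ in $Q^i$ is the lattice of $G^i/(G^i\cap(M+G^{i+1}))$, a quotient of $G^i/G^{i+1}$.
So this image is free, by \ref{su:charts} and (U2).
It agrees with $Q^i$ in codimension one by assumption, and hence equals $Q^i$, as $\cO_{Y',x}$ is normal.
Thus $E_x/M_x$ is an iterated extension of free $\cO_{Y',x}$-modules.

Now let $M'$ be another open periodic submodule, and consider the inclusion
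\[
A\coloneqq M_x/(M\cap M')_x\hookrightarrow A'\coloneqq(M+M')_x/M'_x .
\]
We must show that it is onto.
Otherwise, localise at a generic point $x'$ of the support of $A'/A$.
Then $\dim\cO_{Y',x'}\geq2$ by assumption.
The module $A$ is the kernel of $E_x/(M\cap M')_x\to E_x/M_x$, so it has depth at least $2$ at $x'$ by the first paragraph.
Also, $x'$ is not an associated point of $A'$.
The exact sequence of local cohomology
\[
0=H^0_{x'}(A')\to H^0_{x'}(A'/A)\to H^1_{x'}(A)=0
\]
shows that $(A'/A)_{x'}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:open}]
Let $x$ be uniform, and take the neighbourhood given by Lemma~\ref{l:first}.
Remove the closures of the finitely many points in Lemma~\ref{l:divisors}.
None of these closures contains $x$.
All the remaining points are uniform by Lemma~\ref{l:hartogs}.
\end{proof}

\section{Chains of curves in the closed fibre}\label{s:chain}

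\begin{setup}\label{su:branch}\textbf{Uniform branches.}
Keep the notation of Section~\ref{s:uniform}.
Let $x\in Y'$ be a closed uniform point with image $y\in Y$.
Put $S=\wh\cO_{\cX,y}=\wh\cO_x$ and $\fp=\fp_xS$.
Then $\fp$ is the prime ideal of a smooth formal branch of $Y$ at $y$.
We call $(\eta,y,\fp)$ a \textit{uniform branch}.

Write $E_S=E_x\otimes S$.
For any periodic $M\subseteq E_\eta$, open or not, put
\[
\wh M\coloneqq E_S\cap MS_\fp .
\]
If $M$ is open, then $\wh M=M_xS$ by \eqref{eq:bc}.
In particular, $\wh{\fm^mE_\eta}=\fp^mE_S$.
For a subquotient $N=M/M'$, put $\wh N=\wh M/\wh{M'}\subseteq N\otimes_RS_\fp$.

For $M\subseteq E_\eta$ and $M'\subseteq E'_\eta$, let $MM'$ be the image of $M\otimes M'$ in $(E\otimes E')_\eta$.
For a submodule $M$ of a free module, let $I_e(M)$ be the ideal generated by the $e\times e$ minors of a matrix whose columns generate $M$.
\end{setup}

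\begin{lemma}\label{l:exact}
For a uniform branch and periodic submodules $M,M'$, the following hold.
\begin{enumerate}
\item $\wh{M+M'}=\wh M+\wh{M'}$.
\item An equivariant map of subquotients $\varphi\colon N\to N'$ sends $\wh N$ into $\wh{N'}$.
If $\varphi$ is surjective, it sends $\wh N$ onto $\wh{N'}$.
\item $\wh{MM'}=\wh M\,\wh{M'}$.
\item $I_e(M)$ is periodic, and $\wh{I_e(M)}=I_e(\wh M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $A_m=(M+\fm^mE_\eta)^\wedge$.
Krull's intersection theorem over $S_\fp$ gives $\bigcap A_m=\wh M$, and (U3) gives $A_m=A_{m+1}+\fp^mE_S$.
Since $S$ is $\fp$-adically complete, successive approximation yields $A_m=\wh M+\fp^mE_S$.
The same holds for $M'$.
Using (U3) again, we get $\wh{M+M'}\subseteq\wh M+\wh{M'}+\fp^mE_S$ for all $m$.
This proves (1).

(2) The graph $\Gamma$ of $\varphi$ is a periodic submodule of the subquotient $N\oplus N'$.
Apply (1) to $\Gamma+N'=N\oplus N'$ for the first assertion, and to $\Gamma+N=N\oplus N'$ for the second.

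(3) Put $M^i=M\cap G^i$, and define $M'^j$ likewise.
By \ref{su:charts}, the modules $M^i/M^{i+1}$ and $M'^j/M'^{j+1}$ are equivariantly isomorphic to elementary subquotients $N_i$ and $N'_j$.
By (2), these isomorphisms are compatible with $N\mapsto\wh N$.
The tensor product $N_i\otimes N'_j$ is an elementary subquotient too.
Moreover $(N_i\otimes N'_j)^\wedge=\wh{N_i}\otimes\wh{N'_j}$, because all the periodic subspaces involved extend to subbundles by (U2).

Fix $m$, and let $l$ be the index with $G^l=\fm^mE_\eta$.
Start from $\fm^m(E\otimes E')_\eta$, and add the modules $M^iM'^j$ with $0\leq i,j<l$ one at a time, in order of decreasing $i+j$.
At each step $P\subseteq P'=P+M^iM'^j$, there is an equivariant surjection $N_i\otimes N'_j\to P'/P$.
By (2), we get $\wh{P'}=\wh P+\wh{M^i}\,\wh{M'^j}$.
Therefore $\wh{MM'}\subseteq\wh M\,\wh{M'}+\fp^m(E\otimes E')_S$ for all $m$.
This gives one inclusion, and the other is clear.

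(4) The ideal $I_e(M)$ is the image of the product of $e$ copies of $M$ and $e$ copies of $E^\vee_\eta$ under the determinant pairing.
Apply (3) and (2).
\end{proof}

\begin{setup}\label{su:carrier}\textbf{Carriers.}
In what follows, a \textit{curve} is a smooth connected curve $H$ over $\bF$, not necessarily proper, with a morphism $h\colon H\to\oX$.
Let $B$ be an integral Noetherian scheme dominating $\Spec\Lambda$, with a $\Lambda$-morphism $\iota\colon B\to\cX$.
We say that $B$ \textit{carries} $H$ if we are given an immersion $H\hookrightarrow B$ over $\Lambda$ with $\iota|_H=h$, and $B$ is regular at all points of $H$.

Let $z_B\in\cX$ be the image of the generic point of $B$.
Suppose that its orbit stays in $\cU$, and let $\cW$ be the reduced closure of this orbit.
For each periodic $\eta$, the ideal $\fa\subseteq R$ of $\cW$ is periodic.
Let $(\eta,y,\fp)$ be a uniform branch, and let $a\in H(\bF)$ with $h(a)=y$.
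We say that $B$ \textit{follows $(\eta,y,\fp)$ at $a$} if $\wh\fa$ maps to zero under $S\to\wh\cO_{B,a}$.

Geometrically, this says that the germ of $B$ at $a$ lies on a formal branch of $\cW$ which contains the branch $\fp$ of $Y$.
It implies that $\fa\neq R$, that is, $Y\subseteq\cW$.
\end{setup}

The next proposition is the inductive step.
Note that $\eta^+$, $H^\circ$ and $\fp^+$ do not depend on $B$.

\begin{proposition}\label{p:step}
Let $(\eta,y,\fp)$ be a uniform branch.
Let $h\colon H\to\oX$ be a curve with $h(H)\not\subseteq Y$, and let $a\in H(\bF)$ with $h(a)=y$.
Then there are a periodic point $\eta^+$ with closure $Y^+\supsetneq Y$, a dense open subset $H^\circ\subseteq H$, and for each $b\in H^\circ(\bF)$ a uniform branch $(\eta^+,h(b),\fp^+)$, with the following property.
If $B$ carries $H$ and follows $(\eta,y,\fp)$ at $a$, then it follows $(\eta^+,h(b),\fp^+)$ at $b$.
\end{proposition}

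\begin{proof}
\textit{Step 1: the subvariety $Y^+$.}
Let $\fq$ be the kernel of $S\to\wh\cO_{H,a}$.
It is a prime ideal which contains $\fs$ but not $\fp$.
By Lemma~\ref{l:exact}(1), there is a largest periodic ideal $\fn\subseteq R$ with $\wh\fn\subseteq\fq$.

Some product of minimal primes of $\fn$ lies in $\fn$, and these primes are periodic.
As $\fq$ is prime, one of them, say $\fn'$, satisfies $\wh{\fn'}\subseteq\fq$.
By maximality, $\fn=\fn'$ is prime.
We have $\fs R\subseteq\fn$ because $\wh{\fs R}=\fs S$, and $\fn\neq\fm$ because $\wh\fm=\fp$.
Thus, by Lemma~\ref{l:periodic}, $\fn$ defines a periodic point $\eta^+\in\oX$ with closure $Y^+\supsetneq Y$.
Its orbit stays in $\cU$ since it specialises to $\eta$.

For periodic $M,M'\subseteq E_\eta$, we claim that
\begin{equation}\label{eq:loc}
M_\fn=M'_\fn\quad\Longrightarrow\quad(\wh M)_\fq=(\wh{M'})_\fq .
\end{equation}
Indeed, the annihilator $\fc$ of $(M+M')/M$ is periodic and is not contained in $\fn$.
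So $\wh\fc\not\subseteq\fq$, while $\wh\fc\,\wh{M'}\subseteq\wh M$.
The claim follows by symmetry.

\smallskip
\textit{Step 2: a chart for $\eta^+$.}
Let $e$ be the codimension of $Y^+$ in $\oX$, and put $J=\wh\fn$.
The completed local ring of $Y^+$ at $y$ is reduced and equidimensional.
So $J$ is the intersection of the primes of those formal branches of $Y^+$ which contain the branch $\fp$.
Each of these primes has height $e$ in the regular ring $S/\fs S$.

Consider the periodic submodule $M=\fn\Omega_\eta+R\,d\fn$ of $\Omega_\eta$.
The derivation $d$ induces an equivariant surjection $\fn/\fn^2\to M/\fn\Omega_\eta$.
Lemma~\ref{l:exact}(2) and (3) give $\wh M=J\Omega_S+S\,dJ$, where $d$ is extended continuously to $S$.
Since $Y^+$ is generically smooth, $I_e(M)\not\subseteq\fn$.
By Lemma~\ref{l:exact}(4), we get $I_e(\wh M)\not\subseteq\fq$.
So $J$ contains $e$ elements whose differentials are independent modulo $\fq$.
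They form part of a regular system of parameters of $(S/\fs S)_\fq$, and generate there a prime of height $e$.
It follows that $J_\fq$ is prime and that $(S/J)_\fq$ is regular.
Let $J_0$ be the unique minimal prime of $J$ contained in $\fq$.

The formal branches of a variety are defined over its henselisation.
Hence there are an \'etale neighbourhood $(\cX'',y'')$ of $(\cX,y)$ and an irreducible component $Y''$ of the preimage of $Y^+$ whose ideal generates $J_0$ in $S=\wh\cO_{\cX'',y''}$.
This is a chart for $\eta^+$.
Let $H''$ be the connected component of $H\times_\cX\cX''$ through $(a,y'')$.
Let $\theta$ be its generic point, and let $\xi\in\cX''$ be the image of $\theta$.
Then $\xi$ is the image of $\fq$, so $\xi\in Y''$.

\smallskip
\textit{Step 3: the point $\xi$ is uniform.}
The homomorphism $\cO_\xi\to S_\fq$ is faithfully flat, and the ideal of $Y''$ generates $J_\fq$.
As $(S/J)_\fq$ is regular and $\bF$ is perfect, (U1) holds.

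Let $M^+\subseteq E_{\eta^+}$ be open and periodic.
Then $M=M^+\cap E_\eta$ is periodic, and $E_\eta/M$ has no associated prime other than $\fn$.
By flatness of $R\to S_\fp$, the associated primes of $E_S/\wh M$ are among the minimal primes of $J$.
Only $J_0$ survives localisation at $\fq$.
Comparing with \eqref{eq:bc}, we find
\begin{equation}\label{eq:compare}
M^+_\xi S_\fq=(E_S)_\fq\cap M^+S_{J_0}=(\wh M)_\fq .
\end{equation}
By \eqref{eq:loc}, this remains true for every periodic $M\subseteq E_\eta$ with $M_\fn=M^+$.
Now (U3) at $\xi$ follows from Lemma~\ref{l:exact}(1) and faithful flatness.

For (U2), suppose that $M^+\supseteq\fn E_{\eta^+}$, and let $k$ be the dimension of $M^+/\fn E_{\eta^+}$.
With $M=M^+\cap E_\eta$, we have $I_k(M)\not\subseteq\fn$, and hence $I_k(\wh M)\not\subseteq\fq$.
So $(E_S/\wh M)_\fq$ is generated by $\operatorname{rk}E-k$ elements.
It is a module of rank $\operatorname{rk}E-k$ over the domain $(S/J)_\fq$, and is therefore free.
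By \eqref{eq:compare} and faithful flatness, (U2) holds at $\xi$.

By Proposition~\ref{p:open}, a dense open subset of $H''$ maps to uniform points of $Y''$.
Let $H^\circ\subseteq H$ be its image.
Given $b\in H^\circ(\bF)$, choose $b''\in H''$ over $b$ whose image $x\in Y''$ is uniform.
This defines the uniform branch $(\eta^+,h(b),\fp^+)$.

\smallskip
\textit{Step 4: passing from $a$ to $b$.}
Let $B$ be as in the statement.
The scheme $B''=B\times_\cX\cX''$ contains $H''$ and is regular along it.
Let $T=\wh\cO_{B,a}$, which is also the completed local ring of $B''$ at $(a,y'')$.
Let $\fh\subseteq T$ be the prime ideal of $H$.
Its preimage in $S$ is $\fq$.

Fix $m\geq1$, and consider the open periodic ideal $\fa_m=(\fa+\fn^m)R_\fn$ of $\cO_{\cX,\eta^+}$.
By \eqref{eq:compare} and Lemma~\ref{l:exact},
\[
(\fa_m)_\xi S_\fq=(\wh\fa+J^m)_\fq .
\]
Under $S\to T$, the ideal $\wh\fa$ maps to zero and $J$ maps into $\fh$.
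So $(\fa_m)_\xi$ maps into $\fh^mT_\fh$.
The homomorphism $\cO_{B'',\theta}\to T_\fh$ is faithfully flat, and the maximal ideal $\fm_\theta$ generates $\fh T_\fh$.
Hence $(\fa_m)_\xi$ maps into $\fm_\theta^m$.

It follows that $(\fa_m)_x$ maps into $\fm_\theta^m\cap\cO_{B'',b''}$.
Since $B''$ and $H''$ are regular at $b''$, this is the $m$-th power of the ideal of $H''$.
Now form the ideal $(\fa R_\fn)^\wedge$ for the branch $(\eta^+,h(b),\fp^+)$.
It is contained in $(\fa_m)_x\wh\cO_x$ for every $m$.
By Krull's intersection theorem, it maps to zero in $\wh\cO_{B'',b''}=\wh\cO_{B,b}$.
\end{proof}

\begin{theorem}\label{t:chain}
Let $(\cX,f)$ be a good model and let $V\subseteq\oX$ be a dense open subset.
Let $\cH$ be a set of pointed curves $(H,a,h)$ with $h(a)\in V$.
Assume that for every $y\in V(\bF)$ and every proper closed subset $Y\subsetneq\oX$, some member of $\cH$ satisfies $h(a)=y$ and $h(H)\not\subseteq Y$.

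Then there are members $(H_i,a_i,h_i)$ of $\cH$ and closed points $b_i\in H_i\setminus\{a_i\}$, for $1\leq i\leq r\leq d$, with $h_i(b_i)=h_{i+1}(a_{i+1})$ for $i<r$ and with the following property.
If $B$ carries all the $H_i$, and $b_i=a_{i+1}$ in $B$ for $i<r$, then the orbit of $z_B$ stays in $\cU$ and is dense in $\cX$.
\end{theorem}

\begin{proof}
By Theorem~\ref{t:hru}, there is a periodic closed point $y_0\in V$.
Put $\eta_0=y_0$, and let $\fp_0$ be the maximal ideal of $\wh\cO_{\cX,y_0}$.
Then $(\eta_0,y_0,\fp_0)$ is a uniform branch.

Suppose that we have a uniform branch $(\eta_{i-1},y_{i-1},\fp_{i-1})$ with $y_{i-1}\in V$, and that the closure $Y_{i-1}$ of $\eta_{i-1}$ is not $\oX$.
Choose $(H_i,a_i,h_i)\in\cH$ with $h_i(a_i)=y_{i-1}$ and $h_i(H_i)\not\subseteq Y_{i-1}$.
Apply Proposition~\ref{p:step}, and take $b_i\in H_i^\circ\setminus\{a_i\}$ with $y_i=h_i(b_i)\in V$.
We get a uniform branch $(\eta_i,y_i,\fp_i)$ with $Y_i\supsetneq Y_{i-1}$.
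After $r\leq d$ steps, $Y_r=\oX$.

Let $B$ be as in the statement.
The point $z_B$ specialises to $y_0$, so its orbit stays in $\cU$.
For the first branch we have $\wh\fa=\fa\wh\cO_{\cX,y_0}$.
As $\iota$ factors through $\cW$, the scheme $B$ follows this branch at $a_1$.
By Proposition~\ref{p:step} and induction, it follows $(\eta_i,y_i,\fp_i)$ at $b_i$ for every $i$.
Taking $i=r$ gives $\cW\supseteq\oX$, and Lemma~\ref{l:dense} finishes the proof.
\end{proof}

\section{Smoothing the chain: Proofs of Theorems~\ref{t:rc} and~\ref{t:zdo}}\label{s:proofs}

For rationally connected varieties, we use the smoothing of chains of free rational curves, due to Koll\'ar--Miyaoka--Mori (cf.~\cite[II.7]{Kol}).

\begin{proof}[Proof of Theorem~\ref{t:rc}]
Apply Proposition~\ref{p:model} with $\bk=\oK$, so that $\Lambda\subseteq\oK$ is a henselian discrete valuation ring and $\oX$ has a very free curve.
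Let $\cH$ consist of all pointed very free curves $(\bP^1,a,h)$ in $\oX$, and let $V$ be the union of their images.
For $c\neq a$, we have $H^1(h^*T_{\oX}(-a-c))=0$.
So the evaluation map $\operatorname{Hom}(\bP^1,\oX)\to\oX\times\oX$ at $(a,c)$ is smooth at $h$.
Hence $V$ is open, and the very free deformations of $h$ fixing $h(a)$ sweep out a dense subset of $\oX$.
Thus Theorem~\ref{t:chain} applies.

Glue the resulting curves, by identifying $b_i$ with $a_{i+1}$, into a nodal chain $h\colon C\to\oX$.
Blow up $\bP^1_\Lambda$ a total of $r-1$ times, each time at an $\bF$-point of the newest component which is smooth in the closed fibre.
This gives a regular, flat and projective $\Lambda$-scheme $B$ with generic fibre $\bP^1$ and closed fibre isomorphic to $C$.

The bundle $h^*T_{\oX}$ is ample on each component of the chain, so $H^1(C,h^*T_{\oX})=0$.
Therefore $\operatorname{Hom}_\Lambda(B,\cX)$ is smooth over $\Lambda$ at $h$ (cf.~\cite[II.1.7]{Kol}).
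By Hensel's lemma, $h$ extends to a $\Lambda$-morphism $\iota\colon B\to\cX$.
Let $g\colon\bP^1_{\oK}\to\cX_{\oK}$ be its geometric generic fibre.
The vanishing of $H^1$ persists after twisting down by two smooth points of $C$ lying on $H_1$.
So $g$ is very free, by semicontinuity.

By Theorem~\ref{t:chain}, the generic point of $g(\bP^1)$ has a dense orbit contained in $\cU_{\oK}$.
Hence the image of $g(\bP^1)$ in $X_{\oK}$ is a rational curve with a Zariski dense orbit.
Let $L$ be a finite extension of $K$ over which $f$ and the induced morphism $g_X\colon\bP^1\to X$ are defined.
Each $f^n\circ g_X$ extends to a morphism over $L$, and the images of $\bP^1(L)$ under these morphisms form a Zariski dense subset of $X(L)$.
\end{proof}

In general, we use curves lying over lines in \'etale coordinates, and write down the smoothing.

\begin{proof}[Proof of Theorem~\ref{t:zdo}]
Take a good model as in Proposition~\ref{p:model}.
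Choose an open subset $\cX^\circ\subseteq\cX$ meeting $\oX$, with an \'etale $\Lambda$-morphism $\pi\colon\cX^\circ\to\bA^d_\Lambda$.
Put $V=\cX^\circ\cap\oX$.

For $y\in V(\bF)$ and $w\in\bF^d\setminus\{0\}$, consider the line $u\mapsto\pi(y)+uw$.
Let $H$ be the connected component of $\bA^1\times_{\bA^d}V$ through $a=(0,y)$, with the other points over $u=0$ removed.
A proper closed subset of $V$ has non-dense image in $\bA^d$.
So these pointed curves satisfy the hypothesis of Theorem~\ref{t:chain}.
We obtain a chain $H_1,\dots,H_r$ starting at a point $y_0$, with directions $w_i$ and with $c_i=u(b_i)\neq0$.
Lift $\pi(y_0)$, the $w_i$ and the $c_i$ to $\Lambda$, keeping the notation.

Define $B_0\subseteq\bA^r_\Lambda$ by the equations
\[
(u_i-c_i)\,u_{i+1}=p\qquad(1\leq i<r),
\]
and map it to $\bA^d_\Lambda$ by $\pi(y_0)+\sum u_iw_i$.
Its closed fibre contains the lines
\[
\ell_i=\{u_j=c_j\text{ for }j<i,\quad u_j=0\text{ for }j>i\},
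\]
and $\ell_i$ maps to the $i$-th line of the chain.

For $i<r$, consider the open subset of $B_0$ where $u_2,\dots,u_i$ and the $u_j-c_j$ with $i<j<r$ are invertible.
There we can eliminate all variables except $u_i$ and $u_{i+1}$.
So this subset is an open subscheme of $\Spec\Lambda[u,v]/(uv-p)$.
When $r\geq2$, these subsets cover $\bigcup\ell_i$, as the $c_i$ are units.
When $r=1$, we have $B_0=\bA^1_\Lambda$.
Since $p\notin\fs^2$, the scheme $B_0$ is regular and $\Lambda$-flat along $\bigcup\ell_i$.
Also, $u_1$ identifies $B_0[1/p]$ with an open subscheme of the affine line over $\Lambda[1/p]$.

(1) Here $\dim\Lambda\geq2$.
Choose $t\in\fs$ such that $p$ and $t$ are independent in $\fs/\fs^2$, and put
\[
B_1=B_0\cap\{t=pu_1\}.
\]
It contains every $\ell_i$.
At a closed point of $\bigcup\ell_i$, let $c\in\Lambda$ lift the value of $u_1$.
Modulo the square of the maximal ideal, $t-pu_1$ equals $t-cp$.
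The ring $\Lambda/(t-cp)$ is regular and $p$ is part of a regular system of parameters of it.
So $t-cp$ cuts out a regular divisor of $B_0$ at this point, and hence so does $t-pu_1$.
Moreover, $p$ does not vanish identically on $B_1$ near this point, because $\{p=t=0\}$ has codimension two in $B_0$ there.
Finally, $B_1[1/p]$ is an open subscheme of $\Spec\Lambda[1/p]$.

The scheme $B_1\times_{\bA^d_\Lambda}\cX^\circ$ is \'etale over $B_1$.
It contains the curves $H_i$, with $b_i=a_{i+1}$, and it is regular along their connected union.
Let $B$ be the unique irreducible component containing this union, with its reduced structure.
Then $B$ carries all the $H_i$, and its function field is a finite extension of $\Frac\Lambda$.
An embedding of this field in $\bk$ over $\Lambda$ gives a point $x\in\cX(\bk)$ over $z_B$.

By Theorem~\ref{t:chain}, the orbit of $x$ stays in $\cU_\bk$, and the orbit of $z_B$ is dense in $\cX$.
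The orbit closure of $x$ is defined over a finite extension of $\Frac\Lambda$, and it maps onto the generic fibre of $\cX$.
So it has dimension $d$.
The image of $x$ in $X(\bk)$ is the required point.

(2) Construct $B$ in the same way from $B_0$ in place of $B_1$.
Its generic fibre is a curve over $\Frac\Lambda\subseteq\oQ$.
This curve is not contracted by $\iota$, since $\Lambda$ is a discrete valuation ring and $h_1$ is nonconstant.
By Theorem~\ref{t:chain}, the images of its finitely many geometric components have orbits whose union is dense in $X$.
As $X$ is irreducible, one of these orbits is dense.
\end{proof}

\begin{remark}
Both proofs apply to any dominant rational map which has a good model with the additional properties in Proposition~\ref{p:model}.
They need $\dim B\geq2$, because $B$ has to contain curves in its closed fibre.
A point of $X(\oQ)$ spreads out to a one-dimensional scheme, and this is why Theorem~\ref{t:zdo}(1) excludes $\oQ$.
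\end{remark}

\section{The maximal arithmetic degree: Proof of Theorem~\ref{t:dr}}\label{s:dr}

We follow \cite[\S5]{JSZ}, and use a criterion of Sano and Shibata.

\begin{lemma}[{\cite[Theorem 4.1]{SS}; cf.~\cite[Lemma 5.2]{JSZ}}]\label{l:ss}
Let $f$ be a surjective endomorphism of a projective variety $X$ over $K$, with $\lambda_1(f)>1$.
Let $D\not\equiv0$ be a nef $\bR$-Cartier divisor with $f^*D\sim_\bR\lambda_1(f)D$.
Suppose that the $K$-morphisms $g\colon\bP^1\to X$ with $\deg g^*D>0$ have images whose union is Zariski dense.
Then $(X,f)$ satisfies $(DR)$.
\end{lemma}

The following fact is well known.

\begin{lemma}\label{l:positive}
Let $X$ be a smooth projective variety over $\bk$, let $D\not\equiv0$ be a nef $\bR$-divisor, and let $g\colon\bP^1\to X$ be very free.
Then $\deg g^*D>0$.
\end{lemma}

\begin{proof}
A general complete intersection curve $Z$ of very ample divisors satisfies $D\cdot Z>0$.
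Since $g$ is very free, it has a one-parameter family of deformations which fix $g(0)$ and whose values at $\infty$ are dense in $Z$.
Compactify this family to a smooth projective surface $\Sigma$, with a morphism $e\colon\Sigma\to X$.
Let $\Phi$ be a general fibre, and let $\Sigma_0$ be the section contracted to $g(0)$.

If $\deg g^*D=0$, then the nef class $e^*D$ is orthogonal to $N\Phi+\Sigma_0$, whose square is positive for large $N$.
The Hodge index theorem gives $e^*D\equiv0$.
As a curve in $\Sigma$ maps onto $Z$, this contradicts $D\cdot Z>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dr}]
We have $\lambda_1(f)>1$.
After a finite extension of $K$, there is a nef $\bR$-Cartier divisor $D\not\equiv0$ with $f^*D\sim_\bR\lambda_1(f)D$ (cf.~\cite[Theorem 6.4]{MMSZZ}).
Extend $K$ further so that the morphism $g_X$ from the proof of Theorem~\ref{t:rc} is defined over $K$.
It lifts to a very free curve on a resolution of $X_{\oK}$, so $\deg g_X^*D>0$ by Lemma~\ref{l:positive}.
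Then $\deg(f^n\circ g_X)^*D=\lambda_1(f)^n\deg g_X^*D>0$ for all $n$.
The images of the $f^n\circ g_X$ have Zariski dense union, so Lemma~\ref{l:ss} applies.
\end{proof}

\begin{thebibliography}{MMSZZ}

\bibitem[ABR]{ABR}
E.~Amerik, F.~Bogomolov and M.~Rovinsky, \textit{Remarks on endomorphisms and rational points}, Compos. Math. \textbf{147} (2011), 1819--1842.

\bibitem[AC]{AC}
E.~Amerik and F.~Campana, \textit{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. \textbf{4} (2008), 509--545.

\bibitem[BGR]{BGR}
J.~P.~Bell, D.~Ghioca and Z.~Reichstein, \textit{On a dynamical version of a theorem of Rosenlicht}, arXiv:1408.4744.

\bibitem[BRS]{BRS}
J.~P.~Bell, D.~Rogalski and S.~J.~Sierra, \textit{The Dixmier--Moeglin equivalence for twisted homogeneous coordinate rings}, Israel J. Math. \textbf{180} (2010), 461--507.

\bibitem[Can]{Can}
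S.~Cantat, \textit{Invariant hypersurfaces in holomorphic dynamics}, Math. Res. Lett. \textbf{17} (2010), 833--841.

\bibitem[Fak]{Fak}
N.~Fakhruddin, \textit{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem[GS]{GS}
D.~Ghioca and T.~Scanlon, \textit{Density of orbits of endomorphisms of abelian varieties}, arXiv:1412.2029.

\bibitem[Hru]{Hru}
E.~Hrushovski, \textit{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem[JSZ]{JSZ}
J.~Jia, T.~Shibata and D.-Q.~Zhang, \textit{Potential density of projective varieties having an int-amplified endomorphism}, arXiv:2108.11595.

\bibitem[JXZ]{JXZ}
J.~Jia, J.~Xie and D.-Q.~Zhang, \textit{Surjective endomorphisms of projective surfaces: the existence of infinitely many dense orbits}, Math. Z. \textbf{303} (2023).

\bibitem[Kol]{Kol}
J.~Koll\'ar, \textit{Rational curves on algebraic varieties}, Springer, Berlin, 1996.

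\bibitem[MMSZZ]{MMSZZ}
Y.~Matsuzawa, S.~Meng, T.~Shibata, D.-Q.~Zhang and G.~Zhong, \textit{Invariant subvarieties with small dynamical degree}, Int. Math. Res. Not. IMRN (2022).

\bibitem[MW]{MW}
Y.~Matsuzawa and L.~Wang, \textit{Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps}, Trans. Amer. Math. Soc. \textbf{377} (2024).

\bibitem[MX]{MX}
Y.~Matsuzawa and J.~Xie, \textit{Arithmetic degree and its application to Zariski dense orbit conjecture}, arXiv:2409.06160.

\bibitem[MS]{MS}
A.~Medvedev and T.~Scanlon, \textit{Invariant varieties for polynomial dynamical systems}, Ann. of Math. (2) \textbf{179} (2014), 81--177.

\bibitem[vdPS]{vdPS}
M.~van der Put and M.~F.~Singer, \textit{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, Berlin, 1997.

\bibitem[SS]{SS}
K.~Sano and T.~Shibata, \textit{Zariski density of points with maximal arithmetic degree}, arXiv:2007.15180.

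\bibitem[Var]{Var}
Y.~Varshavsky, \textit{Intersection of a correspondence with a graph of Frobenius}, arXiv:1405.6381.

\bibitem[Xie19]{Xie19}
J.~Xie, \textit{The existence of Zariski dense orbits for endomorphisms of projective surfaces}, with an appendix in collaboration with T.~Tucker, arXiv:1905.07021.

\bibitem[Xie21]{Xie21}
J.~Xie, \textit{Remarks on algebraic dynamics in positive characteristic}, arXiv:2107.03559.

\bibitem[Xie24]{Xie24}
J.~Xie, \textit{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.

\bibitem[Xie25]{Xie25}
J.~Xie, \textit{Numerical action for endomorphisms}, arXiv:2502.04779.

\end{thebibliography}

\end{document}
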